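# The sum of digits of primes in Pisot numeration systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Drmota, Müllner and Spiegelhofer proved a local limit theorem for the Zeckendorf sum of digits of primes. It implies that every large $k$ is the digit sum of a prime. We extend this to every Pisot numeration system, including the Tribonacci system. We also obtain an asymptotic formula when $k$ differs from its mean by a positive proportion of the number of digits, with relative error $O(\exp(-c\sqrt{\log x}))$. Both the range and the error term are new for Fibonacci numbers as well.

## 1. Introduction

Let $\beta>1$ be a Pisot number, possibly an integer, with minimal polynomial $P$ of degree $d$. A *Pisot numeration system* is a sequence of integers $1=G_0<G_1<\cdots$ satisfying the linear recurrence with characteristic polynomial $P$. Every integer $n\ge0$ has a unique greedy expansion $n=\sum_j\varepsilon_j(n)G_j$ with nonnegative integer digits, characterised by
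$$r_\nu(n):=\sum_{j<\nu}\varepsilon_j(n)G_j<G_\nu\qquad\text{for all }\nu .$$
Put $s(n)=\sum_j\varepsilon_j(n)$. We write $L=\log_\beta x$ and $e(t)=\exp(2\pi it)$, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. The letter $p$ denotes a prime. All constants may depend on the system, and $c>0$ may change from line to line.

### Previous results

For the Zeckendorf system $G_j=F_{j+2}$, Drmota, Müllner and Spiegelhofer [DMS] proved that
$$\#\{p\le x:s(p)=k\}=\frac{\pi(x)}{\sqrt{2\pi\sigma^2L}}\Big(\exp\Big(-\frac{(k-\mu L)^2}{2\sigma^2L}\Big)+O(L^{-1/2+\epsilon})\Big).\tag{1.1}$$
Here $\mu$ and $\sigma^2$ are the mean and variance of $s$ per digit; they are defined for a general system in §6. Formula (1.1) is an asymptotic only for $|k-\mu L|\ll\sqrt{L\log L}$.

The analogue for integer bases is due to Drmota, Mauduit and Rivat [DMR], building on Mauduit and Rivat [MR]. Also for integer bases, Naslund [Na] gave lower bounds for the tails of the distribution, and Lehmann [Le] gave an explicit threshold beyond which all admissible decimal digit sums occur.

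For other recurrences, Madritsch and Thuswaldner [MT] obtained levels of distribution. Jelinek [Je] proved Gowers-type estimates under the finiteness property (F). Chang and Verwee [CV] counted primes with fixed terminal digits. To our knowledge, the analogues of the theorems of [DMS] have remained open even for the Tribonacci system [DMS, Problem 8].

### New results

Let $g$ be the product of the primes modulo which $(G_j)$ is eventually constant. Such a prime divides $P(0)$ or, by running the recurrence backwards, $G_1-1$. Hence $g$ is finite, and $g=1$ for the Fibonacci system and for the Tribonacci system $1,2,4,7,13,\dots$.

Call $k$ *admissible* if $k\equiv s(u)\pmod g$ for some $u\ge 0$ coprime to $g$. If $k$ is not admissible, then $s(p)=k$ forces $p\mid g$.

**Theorem 1.** *For every Pisot numeration system there are $\delta,c>0$ such that, for all large $x$ and all admissible $k$ with $|k-\mu L|\le\delta L$,*
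$$\sum_{\substack{p<x\\ s(p)=k}}\log p=\frac g{\varphi(g)}\,\#\{n<x:\ s(n)=k,\ (n,g)=1\}\,\Big(1+O\big(\exp(-c\sqrt{\log x})\big)\Big),$$
*and the main term is positive. In particular, a sufficiently large integer is the digit sum of a prime if and only if it is admissible.*

For the Zeckendorf system this gives
$$\sum_{p<F_{N+2},\ s(p)=k}\log p=\binom{N+1-k}{k}\Big(1+O\big(\exp(-c\sqrt N)\big)\Big)\qquad(|k-\mu N|\le\delta N).$$
We are not aware of such a formula even in base $2$. Theorem 1 also shows that, for every large $k$, some prime is a sum of $k$ distinct Tribonacci numbers, no three of them consecutive.

Put $\Lambda_g(n)=\frac g{\varphi(g)}\mathbf 1_{(n,g)=1}$. Theorem 1 follows from an estimate that holds off the unit circle.

**Theorem 2.** *There are $\delta_1,c>0$ such that, uniformly for complex $z$ with $\big||z|-1\big|\le\delta_1$,*
$$\sum_{n<x}\big(\Lambda(n)-\Lambda_g(n)\big)z^{s(n)}\ll \exp(-c\sqrt{\log x})\sum_{n<x}|z|^{s(n)}.$$

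On the unit circle we also prove a power saving.

**Theorem 3.** *Uniformly for real $\vartheta$,*
$$\sum_{n<x}\Lambda(n)\,e(\vartheta s(n))\ll x^{1-c\|P(1)\vartheta\|^2}(\log x)^5.$$

**Corollary 4.** *Suppose that $g=1$.*

(a) *Formula (1.1) holds with $\epsilon=0$, uniformly in $k$.*

(b) *For every $m\ge1$ there is $c_m>0$ such that $\#\{p\le x:s(p)\equiv a\bmod m\}=\pi(x)/m+O_m(x^{1-c_m})$ for all $a$.*

These results answer [DMS, Problem 8], with $\|2\vartheta\|$ in place of $\|\vartheta\|$ in the Tribonacci exponential sum bound. We do not compute $\delta$ or the threshold for $k$.

### Method

In §3 we eliminate blocks of digits by suitable shifts. This idea comes from Spiegelhofer [Sp] and is used for type I sums in [DMS]. We choose the shifts by a quantitative Kronecker argument, so that they act in a prescribed way on the one remaining block. This treats type I and type II sums together. It reduces both to a box norm on $\{0,1\}^K$, estimated as in [BNS]. The factor $P(1)$ also appears in [Je].

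Near the points with $z^{P(1)}=1$ this argument saves nothing. There we use the circle method with a small Fourier norm, in the spirit of Bourgain [Bo] and Maynard [Ma]. We work with an $L^\alpha$ norm, for some $\alpha<2$, in place of their $L^1$ norms.

Besides textbook results, we use one theorem. Let $\operatorname{Fin}(\beta)$ be the set of nonnegative reals whose greedy $\beta$-expansion is finite.

**Theorem W** (Barge [Ba]). *If $\beta$ is a Pisot number and $0\le t\in\mathbb Z[1/\beta]$, there are arbitrarily small $y\in\operatorname{Fin}(\beta)$ with $t+y\in\operatorname{Fin}(\beta)$.*

## 2. Digits, barriers and cubes

Let $\mathcal O=\mathbb Z[\beta]$. For $y\in\mathbb Q(\beta)$, let $|y|^*$ be the largest modulus of $y$ under the $d-1$ non-identity embeddings, with $|y|^*=0$ if $d=1$. Then $|\beta|^*<1$. A subset of $\mathcal O$ on which $|y|$ and $|y|^*$ are bounded is finite. Taking norms shows that, for $y$ in a fixed finitely generated additive subgroup of $\mathbb Q(\beta)$ and $H\ge1$,
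$$y\ne0,\quad |y|^*\ll H\quad\Longrightarrow\quad |y|\gg H^{-d}.\tag{2.1}$$

Define additive maps $\Phi_j:\mathcal O\to\mathbb Z$ by $\Phi_j(\beta^i)=G_{i+j}$. There is a positive $\xi\in\mathbb Q(\beta)$ with
$$\Phi_j(y)=\operatorname{Tr}(\xi\beta^jy)=\xi\beta^jy+O(|y|^*).\tag{2.2}$$

### The digit graph

We use Parry's automaton. Starting from the vertex $1$, draw from each vertex $y$ an edge labelled $a$ to $\min(1,\beta y-a)$, for each integer $0\le a<\beta y$. The vertices lie in $\mathcal O\cap(0,1]$ and have bounded $|\cdot|^*$, so there are finitely many. Fix $\kappa\ge1$ such that the word $0^\kappa$ leads from every vertex to $1$.

A path with labels $a_{\ell-1}\dots a_0$ has *value* $w=\sum a_i\beta^i$. All values satisfy $|w|^*\le C_0$ for some constant $C_0\ge1$.

Fix $j_0$ such that $0<\Phi_j(y)\le G_j$ for all vertices $y$ and all $j\ge j_0$. For such $j$, the interval $[0,\Phi_{j+1}(y))$ is the disjoint union of the intervals $aG_j+[0,\Phi_j(y'))$, taken over the edges $y\xrightarrow{a}y'$.

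By iteration, the paths of length $\ell$ from $y$ partition $[0,\Phi_{j+\ell}(y))$ into *cells* $\Phi_j(w)+[0,\Phi_j(y'))$, where $w$ is the value of the path and $y'$ its endpoint. Each cell has length $\asymp\beta^j$. On it, the digits at the positions $[j,j+\ell)$ are the labels of the path, and the higher digits vanish.

A *loop* is a path from $1$ to $1$. Let $\mathcal W$ be the set of values of loops, and let $\bar s(w)$ be the label sum of a loop with value $w$. Then $\beta\mathcal W\subset\mathcal W$, and
$$r_j(\Phi_j(w)+u)=u,\qquad s(\Phi_j(w)+u)=\bar s(w)+s(u)\tag{2.3}$$
for $w\in\mathcal W$, $j\ge j_0$ and $0\le u<G_j$.

Let $\mathbf q$ be a fixed loop beginning with $0^\kappa$, so that it can be read from every vertex. Take $J$ disjoint blocks of $|\mathbf q|$ consecutive positions in $[j_0,N)$. Let $\operatorname{occ}(n)$ count the blocks on which the digits of $n$ spell $\mathbf q$.

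Choose $n<G_N$ uniformly and reveal its digits from the top. By comparing cell lengths, each block spells $\mathbf q$ with conditional probability at least some $c_{\mathbf q}>0$. Hence
$$\sum_{n<G_N}(1-t)^{\operatorname{occ}(n)}\le G_N\exp(-c_{\mathbf q}tJ)\qquad(0\le t\le1).\tag{2.4}$$
For $t=1$ this bounds the number of $n$ with $\operatorname{occ}(n)=0$.

**Lemma 5.** *Let $F\subset\mathcal O\cap[0,\infty)$ be finite, with $0\in F$, and let $\epsilon>0$. There is $x_0\in[0,\epsilon)$ such that $\beta^n(x_0+F)\subset\mathcal W$ for all large $n$. Consequently, for any finite $F\subset\mathcal O$ and large $n$, some translate of $\beta^nF$ lies in $\mathcal W$.*

*Proof.* If $0\le t<y$ and $a=\lfloor\beta t\rfloor$, then $0\le\beta t-a<\min(1,\beta y-a)$. So a finite greedy expansion is a path from $1$, and appending $0^\kappa$ makes it a loop.

We use induction on $|F|$, starting with $F=\{0\}$ and $x_0=0$. Suppose that $\beta^n(x_0+F)\subset\mathcal W$, and let $\Delta$ be a new element. As $\mathcal O\subset\mathbb Z[1/\beta]$, Theorem W gives $y\in\operatorname{Fin}(\beta)$ with $y<\min(\beta^{-n},\epsilon-x_0)$ and $x_0+\Delta+y\in\operatorname{Fin}(\beta)$. Then $x_0+y$ works for $\Delta$. It also works for $F$, by appending the expansion of $\beta^ny<1$ to the old loops. ∎

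The next lemma gives a word that stops carries in both directions.

**Lemma 6 (barriers).** *Let $C\ge1$. There are an integer $D$, with $3G_j\le G_{j+D}$ for all $j$, and loops $\mathbf b^+,\mathbf b^-$ of length $D$, both beginning with $0^\kappa$, with the following property. Suppose that $\nu$ is large and that the digits of $n$ on $[\nu-D,\nu+D)$ spell $\mathbf b=\mathbf b^+\mathbf b^-$. Then*
$$r_\nu\big(n+\Phi_{\nu+D}(y)+u\big)=r_\nu(n)+u$$
*for all $y\in\mathcal O$ and $u\in\mathbb Z$ with $|y|^*\le C$ and $|u|\le G_{\nu-D}$, provided the argument is nonnegative.*

In this situation we call $\nu$ a *cut* of $n$.

*Proof.* Let $F$ be the finite set of $\Delta\in\mathcal O$ with $|\Delta|\le2$ and $|\Delta|^*\le C+2C_0$. Choose $0<\epsilon\le\beta^{-\kappa}$ such that $2\epsilon\le|\Delta|$ for all nonzero $\Delta\in F$. Apply Lemma 5 to $F\cap[0,\infty)$, and take $D=2D'+1$ large. Let $\mathbf b^+$ be the loop of length $D$ with value $\beta^Dx_0$, and let $\mathbf b^-=0^{D'}10^{D'}$.

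The digits of $n$ at positions $\ge\nu$ form a loop. The shape of $\mathbf b^-$ gives $0\le v<G_\nu$, where $v=r_\nu(n)+u$. So $n'=n+u$ has the same digits as $n$ at positions $\ge\nu$, and
$$r_{\nu+D}(n')=\Phi_\nu(\beta^Dx_0)+v.$$

Put $n''=n'+\Phi_{\nu+D}(y)$. Both $n'-r_{\nu+D}(n')$ and $n''-r_{\nu+D}(n'')$ are images of path values under $\Phi_{\nu+D}$. Therefore
$$r_{\nu+D}(n'')-r_{\nu+D}(n')=\Phi_{\nu+D}(\Delta)\quad\text{with}\quad|\Delta|^*\le C+2C_0.$$
The left side has modulus less than $G_{\nu+D}$, so $\Delta\in F$ by (2.2). Thus
$$r_{\nu+D}(n'')=\Phi_\nu\big(\beta^D(x_0+\Delta)\big)+v.$$
If $\Delta<0$, then $\beta^D(x_0+\Delta)+1<0$, and the right side is negative for large $\nu$. This is impossible. Hence $\beta^D(x_0+\Delta)\in\mathcal W$, and (2.3) gives $r_\nu(n'')=v$. ∎

We will often use that $r_{\nu'}(n)-r_\nu(n)$ determines the digits of $n$ on $[\nu,\nu')$, and that $n-r_\nu(n)$ determines those on $[\nu,\infty)$.

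A *$K$-cube* is a tuple $(w;v_1,\dots,v_K)$ in $\mathcal O$ such that $w+\omega\cdot v\in\mathcal W$ for all $\omega\in\{0,1\}^K$. Its *defect* is $\sum_\omega(-1)^{K-|\omega|}\bar s(w+\omega\cdot v)$.

**Lemma 7.** *For every $K\ge2$ there is a $K$-cube with defect $P(1)$.*

*Proof.* For $K\ge1$, the defects of $K$-cubes form a subgroup $I_K$ of $\mathbb Z$. Indeed, reflecting a cube changes the sign of its defect, and concatenating the loops of two cubes adds their defects.

For $v\in\mathcal O^K$, let $E(v)\in\mathbb Z/I_{K+1}$ be the defect of any cube with edges $\beta^nv$, for any $n\ge0$. Such a cube exists by Lemma 5. The class is well defined, because multiplying a cube by $\beta$ preserves its defect, and two cubes with the same edges are opposite faces of a $(K+1)$-cube. In particular $E(\beta v)=E(v)$.

Apply Lemma 5 to the set $\{0,v_1,v_1+v_1'\}+\{\sum_{i\ge2}\omega_iv_i:\omega_i\in\{0,1\}\}$. The resulting defects telescope, so $E$ is additive in $v_1$. Likewise it is additive in each variable.

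For $K=1$ we have $E(\beta^j)=1$. Hence $0=E(P(\beta))=P(1)$, that is, $P(1)\in I_2$.

For $K\ge2$ we have $E(\beta^{j_1},\dots,\beta^{j_K})=0$ if the exponents differ pairwise by more than $\kappa$. Indeed, with $w=0$ and $n=\kappa$ the vertex $\omega$ has label sum $|\omega|$. By additivity, $E$ vanishes on $\prod_{i=0}^{K-1}\beta^{i(d+\kappa)}\mathcal O$. By invariance under $\beta$, it vanishes identically. Hence $I_K\subset I_{K+1}$ for $K\ge2$. ∎

## 3. Bilinear sums and Theorem 3

Put $f(n)=e(\vartheta s(n))$ and $\Theta=\|P(1)\vartheta\|^2$.

**Proposition 8.** *Let $X=MN$ be large, with $N\ge1$ and $M\ge X^{1/4}$. With $I$ ranging over the subintervals of $[1,M]$,*
$$\sum_{n_1\le N}\max_I\Big|\sum_{m\in I}f(mn_1)\Big|\ll X^{1-c\Theta}(\log X)^{3/2}.\tag{3.1}$$
*If also $N\ge X^{1/4}$, then*
$$\sum_{n_1,n_2\le N}\max_I\Big|\sum_{m\in I}f(mn_1)\overline{f(mn_2)}\Big|\ll NX^{1-c\Theta}(\log X)^{3/2}.\tag{3.2}$$

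*Proof.* We prove both bounds together.

**Step 1: windows and sites.** Put
$$T=1000d^2,\quad i_*=80d^2,\quad \ell=\Big\lfloor\frac{\log_\beta X}{3T+3}\Big\rfloor,\quad Y=\beta^\ell,\quad b_i=(3i+4)\ell,$$
$$B=\beta^{b_{i_*}},\quad Q=\lfloor Y^{13}\rfloor,\quad R=Y^{27d},\quad Z=\lceil B^3\rceil .$$
Then
$$X\asymp Y^{3T+3},\qquad (QR)^{d+2}\le B^{1/2},\qquad ZY^6\le X^{1/4}.\tag{3.3}$$

*Window* $i$ is the set of positions $[3i\ell,(3i+3)\ell)$ for $0\le i<T$, and $[3T\ell,\infty)$ for $i=T$. Write $f=\prod_{i\le T}f_i$, where $f_i$ involves only the digits in window $i$.

The summand $F(m)$ in (3.1) or (3.2) is a product of factors $f_i(mn_1)$ and, in (3.2), $\overline{f_i(mn_2)}$. We keep the factor $f_{i_*}(mn_1)$ and number the others $\iota=1,\dots,K$. Here $K=T$ or $K=2T+1$, a constant. When discussing factor $\iota$, we write $i$ for its window and $n'$ for its variable, which is $n_1$ or $n_2$.

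Take a $K$-cube $(w;v)$ with defect $P(1)$. Its vertices are the values of loops $\mathbf w_\omega$ of a common length $\lambda$. Take the barrier $\mathbf b$ of Lemma 6 for
$$C=1+(1-|\beta|^*)^{-1}\sum_\iota|v_\iota|^*.$$
In $[(3i_*+1)\ell,(3i_*+2)\ell)$ place $\gg\ell$ disjoint blocks $[j-2D,j+\lambda+2D)$, indexed by a set $\mathcal J$ of *sites* $j$.

Let $\omega_j\in\{0,1\}^K$ for $j\in\mathcal J$. Both $\Phi_j(w)$ and $\Phi_j(w+\omega_j\cdot v)$ lie in $[0,G_{j+\lambda}-G_j]$. Induction on $j'\in\mathcal J$ therefore gives
$$\Big|u+\sum_{j\le j'}\Phi_j(\omega_j\cdot v)\Big|\le G_{j'+\lambda}\qquad\text{if }|u|\le G_{\min\mathcal J}.\tag{3.4}$$
By the choice of $C$, for every position $b$,
$$\sum_{j\ge b}\Phi_j(\omega_j\cdot v)=\Phi_b(y)\qquad\text{with }|y|^*\le C-1.\tag{3.5}$$

Call an integer $k\le X$ *regular* if its digits contain $\mathbf b$ within each of the blocks $[a\ell,(a+1)\ell)$, $1\le a\le3T$. Call a site *active* for $k$ if the digits of $k$ spell $\mathbf b\mathbf w_0\mathbf b$ on its block. Let $\operatorname{act}(k)$ be the number of active sites.

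**Step 2: periods.** A *period of window $i$* is an integer $\Phi_{b_i}(y)+u$ with $|y|^*\le C$ and $|u|\le G_{(3i-1)\ell}$. For $i=0$ the condition on $u$ is replaced by $u=0$. For $i=T$ we require $y=0$.

If $k$ is regular, $t$ is a period of window $i$, and $k+t\ge0$, then
$$f_i(k+t)=f_i(k).\tag{3.6}$$
To see this, take cuts $\nu^-$ and $\nu^+$ of $k$ in the blocks of length $\ell$ just below and just above the window. By Lemma 6, adding $t$ changes both $r_{\nu^-}$ and $r_{\nu^+}$ by $u$. Their difference is therefore unchanged. For $i=0$ or $i=T$, one cut suffices.

Let $\gamma=(\gamma_0,\dots,\gamma_{d-1})$ be such that $(\xi\gamma_r)_r$ is the trace-dual basis of $(\beta^r)_{r<d}$. Then $\sum_r\gamma_r\beta^r=1/\xi$, and $\sum_r\gamma_r\beta'^{\,r}=0$ for each other conjugate $\beta'$. Define
$$\mathcal B_i=\{t\in\mathbb Z:\ \|t\gamma_r\beta^{-b_i}\|\le Y^{-6}\text{ for all }r\}.$$

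For $t\in\mathcal B_i$, let $k_r$ be the integer nearest to $t\gamma_r\beta^{-b_i}$, and put $y=\sum k_r\beta^r$. Then $|y|^*\ll Y^{-6}$, and (2.2) gives $t=\Phi_{b_i}(y)+O(Y^{3i-2})$. So a sum of at most $K\ell$ elements of $\mathcal B_i$ has the form
$$\Phi_{b_i}(y)+u,\qquad |y|^*\le1,\qquad |u|\le\tfrac12G_{(3i-1)\ell}\quad(u=0\text{ if }i=0).\tag{3.7}$$

**Step 3: shifts.**

*Claim.* Outside a proportion $O(1/Y)$ of the $n_1\le N$ in (3.1), or of the pairs $(n_1,n_2)$ in (3.2), the following holds. For every factor $\iota$ and every integer $t$ with $|t|\le G_{(3i_*+2)\ell}$, there is an integer $h$ with $|h|\le Z$ and
$$hn_1-t\in\mathcal B_{i_*},\qquad hn'-t'\in\mathcal B_i.\tag{3.8}$$
Here $t'=t$ if the variable of factor $\iota$ is $n_1$ and $b_i\ge b_{i_*}/2$. Otherwise $t'=0$.

For $\mathbf k,\mathbf k'\in\mathbb Z^d$ with entries at most $Q$ in modulus, put $\phi=\mathbf k\cdot\gamma/B$ and $\phi'=\mathbf k'\cdot\gamma\,\beta^{-b_i}$. We first arrange that, for all such vectors,
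$$\|t\phi+t'\phi'\|\le\tfrac14\qquad\text{or}\qquad\|n_1\phi+n'\phi'\|\ge\tfrac12B^{-2}.\tag{3.9}$$

Call a real number $\psi$ *spread* if $\|q\psi\|\ge B^{-2}$ for all integers $1\le q\le R$. In that case, for any $\psi_0$, the integers $n$ with $\|n\psi+\psi_0\|<\frac12B^{-2}$ are more than $R$ apart. If $\mathbf k\ne0$, then (2.1) gives $Q^{-d}/B\ll|\phi|\ll Q/B$, so $\phi$ is spread. There are three cases.

1. *The variable is $n_2$.* If $\mathbf k=0$, the first alternative in (3.9) holds. Otherwise, for each $n_2$, the second fails for at most $N/R+1\ll N/R$ values of $n_1$.

2. *The variable is $n_1$ and $b_i\ge b_{i_*}/2$.* Here $R|\phi+\phi'|<1/2$ by (3.3). If $|\phi+\phi'|\le1/B$, the first alternative holds, since $t'=t\ll BY^{-2}$. Otherwise $\phi+\phi'$ is spread.

3. *The variable is $n_1$ and $b_i<b_{i_*}/2$.* If $\mathbf k=0$, the first alternative holds. Otherwise let $1\le q\le R$, and apply (2.1) to $q\mathbf k'\cdot\gamma-a\beta^{b_i}$, where $a$ is the integer nearest to $q\phi'$. This shows that $\|q\phi'\|$ is either $0$ or $\gg(QR)^{-d}B^{-1/2}$. On the other hand, $B^{-2}\le|q\phi|\ll(QR)^{-d-1}B^{-1/2}$. So $\phi+\phi'$ is spread.

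When $\phi+\phi'$ is spread in case 2 or 3, the integers $n_1$ violating the second alternative are more than $R$ apart and include $0$. So at most $N/R$ of them lie in $[1,N]$. Altogether we discard a proportion $O(Q^{2d}/R)=O(1/Y)$, and the discarded set does not depend on $t$.

Now assume (3.9). Put
$$\mathbf a=(n_1\gamma/B,\ n'\gamma\beta^{-b_i}),\qquad \mathbf t=(t\gamma/B,\ t'\gamma\beta^{-b_i}),\qquad W(\mathbf x)=\prod_{r=1}^{2d}\cos^{2Q}(\pi x_r).$$
The Fourier coefficients of $W$ are nonnegative, sum to $1$, and are supported in $[-Q,Q]^{2d}$. Also $\widehat W(0)\ge(2Q+1)^{-2d}$. For independent uniform integers $h',h''\in[0,Z)$,
$$\mathbb E\,W\big((h'-h'')\mathbf a-\mathbf t\big)=\sum_{\mathbf m}\widehat W(\mathbf m)\cos(2\pi\mathbf m\cdot\mathbf t)\,\big|\mathbb E\,e(h'\mathbf m\cdot\mathbf a)\big|^2 .$$
By (3.9), each term is nonnegative or has last factor at most $B^{-2}$. So the sum is at least $\widehat W(0)-B^{-2}\gg Y^{-26d}$.

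However, $W(\mathbf x)\le\exp(-Y)$ if some $\|x_r\|>Y^{-6}$. Hence some $h=h'-h''$ satisfies (3.8). This proves the claim.

**Step 4: elimination.** Fix a non-discarded $n_1$, or pair $(n_1,n_2)$. Let $h_{\iota j}$ be the shift given by the claim for factor $\iota$ and $t=\Phi_j(v_\iota)$.

Let $\omega=(\omega_{\iota j})$ be a uniformly random $0$–$1$ matrix with rows $\iota\le K$ and columns $\omega_j$, $j\in\mathcal J$. Put
$$h_\iota=\sum_j\omega_{\iota j}h_{\iota j},\qquad h=\sum_\iota h_\iota,\qquad H=K\ell Z.$$
Let $I'$ be the set of $m$ with $[m-H,m+H]\subset I$. Then
$$\sum_{m\in I}F(m)=\sum_{m\in I'}\mathbb E_\omega F(m+h)+O(H).$$

The integer $h_\iota n'$ is a period of the window $i$ of factor $\iota$. For $i=T$ this follows from $|h_\iota n'|\le HN$ and (3.3).

For $i<T$, the integer $h_\iota n'$ is of the form (3.7), plus possibly $\sum_j\omega_{\iota j}\Phi_j(v_\iota)$. The latter sum occurs only if $i\ne i_*$. If $i<i_*$, it is absorbed into $\Phi_{b_i}(y)$ by (3.5). If $i>i_*$, it has modulus at most $\frac13G_{(3i-1)\ell}$ by (3.4), and is absorbed into $u$.

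By (3.6), we may therefore evaluate factor $\iota$ at $m+h-h_\iota$ instead of $m+h$, unless $(m+h-h_\iota)n'$ is irregular. After this replacement, *factor $\iota$ does not depend on row $\iota$ of $\omega$*.

Now consider the kept factor, and suppose that $k=mn_1$ is regular. By (3.8),
$$hn_1=\sum_j\Phi_j(\omega_j\cdot v)+\Phi_{b_{i_*}}(y)+u,$$
with $y$ and $u$ as in (3.7). Use the cuts $\nu^\pm$ of $k$ around window $i_*$, together with the cuts $j-D$ and $j+\lambda+D$ for each active site $j$. At each of these cuts $\nu$, Lemma 6 applies by (3.4) and (3.5). It gives
$$r_\nu(k+hn_1)=r_\nu(k)+u+\sum_{j<\nu}\Phi_j(\omega_j\cdot v).$$

Take differences at consecutive cuts. Between the two cuts of an active site $j$, the digits $\mathbf b^-\mathbf w_0\mathbf b^+$ become $\mathbf b^-\mathbf w_{\omega_j}\mathbf b^+$. All other digits in the window depend only on $k$ and the inactive columns. So, once the inactive columns are fixed, $f_{i_*}(k+hn_1)$ is a unimodular constant times
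$$\prod_{j\text{ active}}\Psi(\omega_j),\qquad \Psi(\omega_j)=e\big(\vartheta\,\bar s(w+\omega_j\cdot v)\big).$$

For a function $U$ of $K$ independent variables, the box norm is defined by
$$\|U\|_\square^{2^K}=\mathbb E_{x^0,x^1}\prod_{\eta\in\{0,1\}^K}\mathcal C^{|\eta|}U(x_1^{\eta_1},\dots,x_K^{\eta_K}),$$
where $\mathcal C$ is complex conjugation. If $|U_\iota|\le1$ and $U_\iota$ does not depend on $x_\iota$, then $K$ applications of Cauchy–Schwarz give $|\mathbb E\,U\prod_\iota U_\iota|\le\|U\|_\square$.

We take the rows of $\omega$, restricted to the active columns, as the variables. The box norm of $\prod_j\Psi(\omega_j)$ factors over the columns, and equals $\|\Psi\|_\square^{\operatorname{act}(k)}$.

In the definition of $\|\Psi\|_\square$, the product is $1$ if $x_\iota^0=x_\iota^1$ for some $\iota$. Otherwise it is $e(\pm P(1)\vartheta)$, with each sign occurring equally often. Thus
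$$\|\Psi\|_\square^{2^K}=1-2^{-K}\big(1-\cos2\pi P(1)\vartheta\big),\qquad\text{so}\qquad\|\Psi\|_\square\le1-c\Theta.$$

Put $\Xi(k)=(1-c\Theta)^{\operatorname{act}(k)}$ for regular $k$, and $\Xi(k)=1$ otherwise. We have shown that
$$\max_I\Big|\sum_{m\in I}F(m)\Big|\ll H+\sum_{m\le M}\big(\Xi(mn_1)+\Xi(mn_2)\big),$$
where the term with $n_2$ is absent in (3.1).

By (2.4), $\sum_{k\le X}\Xi(k)\ll X^{1-c\Theta}$. Cauchy–Schwarz and the divisor bound $\sum_{k\le X}\tau(k)^2\ll X\log^3X$ then give
$$\sum_{m\le M,\,n\le N}\Xi(mn)\ll X^{1-c\Theta}(\log X)^{3/2}.$$
Finally, $H\ll M/Y$, and we estimate the discarded proportion $O(1/Y)$ trivially. Both (3.1) and (3.2) follow. ∎

*Proof of Theorem 3.* Vaughan's identity [Da, Ch. 24] bounds the sum by a constant times
$$x^{1/3}+\log x\sum_{n\le x^{2/3}}\max_{I\subset[1,x/n]}\Big|\sum_{m\in I}f(mn)\Big|+\Big|\sum_{\substack{m,n>x^{1/3}\\ mn<x}}a_m\Lambda(n)f(mn)\Big|,$$
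where $|a_m|\le\tau(m)$. Split $n$ into dyadic ranges $(N/2,N]$, and put $M=2x/N$. Apply (3.1) to the first sum. Apply Cauchy–Schwarz in $m$, followed by (3.2), to the second. ∎

## 4. Fourier estimates

Let $A(z)$ be the matrix whose $(y,y')$ entry is the sum of $z^a$ over the edges $y\xrightarrow{a}y'$. For $r>0$ the matrix $A(r)$ is primitive. Let $\rho(r)$ be its Perron root. The vector $(y)_y$ is a positive eigenvector of $A(1)$, and shows that $\rho(1)=\beta$.

Write $z=re(\vartheta)$ with $1/2\le r\le2$, and put
$$A_{j,\ell}(\theta)=A\big(ze(G_{j+\ell-1}\theta)\big)\cdots A\big(ze(G_j\theta)\big).$$
Its $(y,y')$ entry is the sum of $z^{\text{label sum}}e(\theta\Phi_j(w))$ over the paths of length $\ell$ from $y$ to $y'$.

We use the matrix norm induced by the maximum norm weighted by the right Perron vector of $A(r)$. It is comparable to the largest modulus of an entry, uniformly in $r$. Put $\Gamma_{j,\ell}(\theta)=\|A_{j,\ell}(\theta)\|/\rho(r)^\ell$. Then
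$$\Gamma_{j,\ell}\le1,\qquad\Gamma_{j,\ell+\ell'}\le\Gamma_{j,\ell}\,\Gamma_{j+\ell,\ell'}.$$

**Lemma 9.** $\ \Gamma_{j,\ell}(\theta)\ll\exp\big(-c\sum_{j\le i<j+\ell}\|\vartheta+G_i\theta\|^2\big)$.

*Proof.* The words $0^{2\kappa+1}$ and $0^\kappa10^\kappa$ lead from every vertex to $1$. They contribute $1+ze(G_i\theta)$ to one entry in each row of $A_{i-\kappa,2\kappa+1}$. Hence $\Gamma_{i-\kappa,2\kappa+1}\le1-c\|\vartheta+G_i\theta\|^2$. Multiply these bounds over the most favourable residue class of $i$ modulo $2\kappa+1$. ∎

A *$(j,\ell)$-set* is a $\beta^{-j-\ell}$-separated subset of an interval of length $\beta^{-j}$.

**Lemma 10.** *There is $\alpha\in(1,2)$ with the following property. For every $\epsilon>0$ there is a neighbourhood $\mathcal U$ of $\{z:z^{P(1)}=1\}$ such that*
$$\sum_{\theta\in\Omega}\Gamma_{j,\ell}(\theta)^\alpha\ll_\epsilon\beta^{\epsilon\ell}$$
*for all $z\in\mathcal U$, $j\ge j_0$, $\ell\ge0$ and all $(j,\ell)$-sets $\Omega$.*

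*Proof.* First suppose that $z^{P(1)}=1$. Then the additive group $\mathcal O$ has a character $\chi$ with $\chi(\beta^i)=z$ for all $i$. Put $\chi_\theta(w)=\chi(w)e(\theta\Phi_j(w))$. An entry of $A_{j,\ell}$ has the form $E(\theta)=\sum_{w\in V}\chi_\theta(w)$, where $V$ is the set of values of the paths of length $\ell$ from $y$ to $y'$.

*Almost invariance.* For $n\le\ell/2$, let $V_n$ be $\beta^n$ times the set of values of the paths of length $\ell-2n$ from $1$. We claim that
$$|V\,\triangle\,(V+v)|\ll\beta^{\ell-cn}\qquad(v\in V_n).\tag{4.1}$$

Take the barrier for $C=C_0$. By (2.4), all but $O(\beta^{\ell-cn})$ of the $w\in V$ contain it both among their lowest $n$ and among their highest $n$ labels. For such $w$ and very large $J$, apply Lemma 6 to $\Phi_J(w)$. It shows that adding $\Phi_J(v)$ changes only digits between the two cuts.

The new word is a path from $1$. It retains the half $\mathbf b^+$ of the upper barrier and everything above it. It also retains the half $\mathbf b^-$ of the lower barrier and everything below it. Both halves begin with $0^\kappa$, so the new word is again a path from $y$ to $y'$.

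Its value $w'$ satisfies $\Phi_J(w')=\Phi_J(w+v)$. For $J$ large in terms of $\ell$, (2.2) forces $w'=w+v$. So $w+v\in V$, which proves (4.1).

*Concentration.* As $w$ runs over the values of the paths of length $\ell$ from one vertex, the numbers $\Phi_j(w)$ are $\gg\beta^j$ apart and of size $O(\beta^{j+\ell})$. Hence the large sieve inequality
$$\sum_{\theta\in\Omega}\Big|\sum_wc_w\chi_\theta(w)\Big|^2\ll\beta^\ell\sum_w|c_w|^2\tag{4.2}$$
holds. Indeed, denote the inner sum by $U(\theta)$. Gallagher's inequality bounds the left side by a constant times $\int(\beta^{j+\ell}|U|^2+\beta^{-j-\ell}|U'|^2)$, taken over an interval of length $O(\beta^{-j})$. The mean value theorem for separated frequencies then gives (4.2).

By (4.1) and (4.2), for $v\in V_n$,
$$\sum_{\theta\in\Omega}|E(\theta)|^2\,|1-\chi_\theta(v)|^2\ll\beta^{2\ell-cn}.$$
Let $\Omega_n$ be the set of $\theta\in\Omega$ with $|\mathbb E_{v\in V_n}\chi_\theta(v)|\ge\frac12$. Since $|V_n|\asymp\beta^{\ell-2n}$, (4.2) gives $|\Omega_n|\ll\beta^{2n}$. Averaging the last display over $v$ gives
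$$\sum_{\theta\in\Omega\setminus\Omega_n}|E(\theta)|^2\ll\beta^{2\ell-cn}.$$
For $n>\ell/2$, both bounds hold with $\Omega_n=\Omega$.

So the $m$-th largest of the numbers $|E(\theta)|/\beta^\ell$ is $O(m^{-1/2-c})$. It follows that $\sum_\Omega\Gamma_{j,\ell}^\alpha\ll1$ for some fixed $\alpha\in(1,2)$.

*Perturbation.* For general $z$, let $\Sigma_\ell(z)$ be the supremum of $\sum_\Omega\Gamma_{j,\ell}^\alpha$ over all $j\ge j_0$ and all $(j,\ell)$-sets. Then
$$\Sigma_{\ell+\ell'}\le2\,\Sigma_\ell\,\Sigma_{\ell'}.$$
To see this, cut the interval into half-open pieces of length $\beta^{-j-\ell}$. On each piece, the sum of $\Gamma_{j+\ell,\ell'}^\alpha$ is at most $\Sigma_{\ell'}$. Choose in each piece a point of $\Omega$ maximising $\Gamma_{j,\ell}$. The points from the even pieces form a $(j,\ell)$-set, and so do those from the odd pieces.

For fixed $\ell$ we have $|\Omega|\le\beta^\ell+1$, and the entries of $A_{j,\ell}$ are continuous in $z$ uniformly in $j$ and $\theta$. So there is a constant $C_1$, independent of $\ell$, such that $\Sigma_\ell\le C_1$ on some neighbourhood $\mathcal U_\ell$ of $\{z^{P(1)}=1\}$. Choose $\ell$ with $2C_1\le\beta^{\epsilon\ell}$, take $\mathcal U=\mathcal U_\ell$, and iterate. ∎

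## 5. Proof of Theorem 2

We may take $x$ to be a large integer. Define $N$ by $G_{N-1}\le x<G_N$, so that $N=L+O(1)$. Write $\rho=\rho(r)$, and put
$$S(z,\theta)=\sum_{n<x}z^{s(n)}e(n\theta),\qquad \mathcal D(\theta)=\sum_{n<x}(\Lambda-\Lambda_g)(n)\,e(-n\theta).$$
The sum to be estimated is $\Pi(z)=\int_0^1S(z,\theta)\mathcal D(\theta)\,d\theta$.

The interval $[0,x)$ is the disjoint union of the intervals $x_{j,a}+[0,G_j)$, where $x_{j,a}=x-r_{j+1}(x)+aG_j$ and $0\le a<\varepsilon_j(x)$. On these intervals,
$$s(x_{j,a}+u)=s(x_{j,a})+s(u),\qquad s(x_{j,a})\ll N-j.\tag{5.1}$$
Fix $\eta$ with $1/\alpha<\eta<1$. For $r$ close enough to $1$, it follows that
$$|S(z,\theta)|\ll\rho^N\sum_{j_0\le j\le N}\beta^{-\eta(N-j)}\,\Gamma_{j_0,j-j_0}(\theta),\qquad S(r,0)\asymp\rho^N.\tag{5.2}$$

Let $\alpha'>2$ be the exponent conjugate to $\alpha$. Put $\epsilon=(1-2/\alpha')/20$, and take $\mathcal U$ from Lemma 10. In §5.1 and §5.2 we assume that $z\in\mathcal U$.

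Let $\mathfrak M(Q)$ be the union, modulo $1$, of the arcs $|\theta-a/q|\le Q/x$ with $q\le Q$ and $(a,q)=1$. It is the whole circle if $Q\ge\sqrt x$.

### 5.1. Minor arcs

We claim that, for $Q\ge2$ and $j_0\le j\le N$,
$$\int_{\mathfrak M(Q)}\Gamma_{j_0,j-j_0}^\alpha\ll\beta^{-j}Q^{4\epsilon}.$$
Averaging Lemma 10 over translates of a grid shows that the integral of $\Gamma_{i,\ell}^\alpha$ over an interval of length $O(\beta^{-i})$ is $O(\beta^{-i-\ell+\epsilon\ell})$. Put $\ell=\lceil2\log_\beta Q\rceil$. If $j-j_0\le2\ell$, the claim follows by integrating over $[0,1]$.

Otherwise, use $\Gamma_{j_0,j-j_0}\le\Gamma_{j_0,\ell}\,\Gamma_{j-\ell,\ell}$. Each arc has length $O(\beta^{\ell-j})$, so the integral of $\Gamma_{j-\ell,\ell}^\alpha$ over it is $O(\beta^{-j+\epsilon\ell})$.

The centres of the arcs are $\beta^{-\ell}$-separated, and their lengths are $O(\beta^{-\ell})$. Hence a choice of one point maximising $\Gamma_{j_0,\ell}$ on each arc splits into $O(1)$ many $(j_0,\ell)$-sets. By Lemma 10, the maxima of $\Gamma_{j_0,\ell}^\alpha$ sum to $O(\beta^{\epsilon\ell})$. This proves the claim.

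By (5.2) and Minkowski's inequality,
$$\|S\|_{L^\alpha(\mathfrak M(Q))}\ll\rho^Nx^{-1/\alpha}Q^{4\epsilon}.$$

Vinogradov's bound [Da, Ch. 25] states that, if $|\theta-a/q|\le q^{-2}$ and $(a,q)=1$, then
$$\sum_{n<x}\Lambda(n)e(n\theta)\ll\big(xq^{-1/2}+x^{4/5}+(xq)^{1/2}\big)\log^4x.$$
Let $2g\le Q\le\sqrt x$ and $\theta\notin\mathfrak M(Q)$. Dirichlet's theorem gives such a fraction with $Q<q\le x/Q$. The periodic function $\Lambda_g$ contributes $O(x/Q)$ to $\mathcal D(\theta)$. So $\mathcal D(\theta)\ll xQ^{-2/5}N^4$.

Since $\int_0^1|\mathcal D|^2\ll xN$, the $L^{\alpha'}$ norm of $\mathcal D$ outside $\mathfrak M(Q)$ is $O(x^{1/\alpha}N^4Q^{-8\epsilon})$. Apply Hölder's inequality on each set $\mathfrak M(2^{i+1}Q)\setminus\mathfrak M(2^iQ)$ and sum over $i\ge0$. We obtain
$$\int_{[0,1]\setminus\mathfrak M(Q)}|S\mathcal D|\ll\rho^NN^4Q^{-4\epsilon}.\tag{5.3}$$

### 5.2. Major arcs

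Take $Q=\exp(c_0\sqrt N)$ with $c_0$ small. The set $\mathfrak M(Q)$ has measure $O(Q^3/x)$. So it suffices to show that $|S\mathcal D|\ll x\rho^NQ^{-4}$ on the arc around each $a/q$.

*Suppose that every prime factor of $q$ divides $g$.* Only finitely many real primitive characters have a conductor composed of such primes, so their real zeros are bounded away from $1$. The prime number theorem for progressions [Da, Ch. 20] then gives
$$\sum_{n<y,\ n\equiv b\ (\mathrm{mod}\ qg)}(\Lambda-\Lambda_g)(n)\ll x\exp(-c\sqrt N)$$
for all $y\le x$ and all $b$. By partial summation, $\mathcal D\ll xQ^2\exp(-c\sqrt N)$. This suffices if $c_0$ is small.

*Suppose that some prime factor of $q$ does not divide $g$.* Put $H_i=G_{i+1}-G_i$. No $d$ consecutive $H_i$ vanish modulo $q$, since otherwise all later ones would. Let $u_i$ be the absolutely least residue of $aH_i$ modulo $q$. Let $1/c_1$ be the sum of the moduli of the coefficients of $P$.

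Suppose that $|u_i|<c_1q$ for $i_0\le i\le i_0+n$, where $n\ge d$. Then these $u_i$ satisfy the recurrence exactly. So $u_{i_0+n}=\operatorname{Tr}(y\beta^n)$, where $y=\xi\sum_{r<d}u_{i_0+r}\gamma_r\ne0$. By (2.1), $|y|\gg q^{-d}$. But $|y|\beta^n\ll q$, so $n\ll\log q$.

Consequently $\|H_ia/q\|\ge c_1$ for $\gg N/\log Q$ indices $i\in[j_0,N/2)$. For these indices, and for $\theta$ on the arc,
$$\|\vartheta+G_i\theta\|+\|\vartheta+G_{i+1}\theta\|\ge c_1/2.$$
Lemma 9 and (5.2) now give $S\ll\rho^N\big(\exp(-c\sqrt N/c_0)+x^{-1/4}\big)$, with $c$ independent of $c_0$. This suffices if $c_0$ is small.

Together with (5.3), this proves Theorem 2 for $z\in\mathcal U$.

### 5.3. The rest of the annulus

Cover the part of the unit circle outside $\mathcal U$ by finitely many closed arcs on which $\|P(1)\vartheta\|\gg1$. If $P=\sum_rP_rX^r$, then
$$\sum_rP_r(\vartheta+G_{i+r}\theta)=P(1)\vartheta.$$
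So Lemma 9 and (5.2) give $S(z,\theta)\ll x^{1-c}$ on these arcs, uniformly in $\theta$. As $\Lambda_g$ is periodic, this and Theorem 3 yield $\Pi(z)\ll x^{1-c}$ there.

The polynomial $\Pi$ has degree $O(N)$. For an arc $E$, the Bernstein–Walsh inequality [Ra, §5.5] states that
$$|\Pi(z)|\le\exp\big(g_E(z)\deg\Pi\big)\max_E|\Pi|,$$
where the Green function $g_E$ is continuous on $\mathbb C$ and vanishes on $E$.

Hence $\Pi(z)\ll x^{1-c/2}\ll\rho^Nx^{-c/4}$ in a fixed small neighbourhood of each arc. These neighbourhoods and $\mathcal U$ cover an annulus around the unit circle. ∎

## 6. Proofs of Theorem 1 and Corollary 4

The simple eigenvalue $\rho(z)$ extends analytically to a neighbourhood of $z=1$. There,
$$A(z)^\ell=\rho(z)^\ell\big(A_\infty(z)+O(\exp(-c\ell))\big),\tag{6.1}$$
where $A_\infty$ is analytic and has positive entries for real $z$. Put
$$\mathcal P(t)=\log\rho(\exp t),\qquad\mu=\mathcal P'(0)>0,\qquad\sigma^2=\mathcal P''(0).$$
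Lemma 9 with $\theta=0$ gives $|\rho(e(\vartheta))|\le\beta\exp(-c\vartheta^2)$ for small $\vartheta$. Hence $\sigma^2>0$.

*Proof of Theorem 1.* If $\delta$ is small, there is a real $t\ll\delta$ with $\mathcal P'(t)=k/L$. Put $r=\exp t$ and $\mathcal M=r^{-k}\rho(r)^L$. For small $\delta$ we have $\mathcal M\ge x^{3/4}$, so higher prime powers are negligible. Theorem 2 and Cauchy's formula on $|z|=r$ give
$$\sum_{p<x,\ s(p)=k}\log p-\sum_{n<x,\ s(n)=k}\Lambda_g(n)\ll\mathcal M\exp(-c\sqrt L).$$
It remains to show that the second sum is $\gg\mathcal M/\sqrt L$.

For each admissible residue class fix $u$ coprime to $g$ with $s(u)\equiv k\pmod g$. Fix $j\ge j_0$ such that $u<G_j$ and $G_i\equiv G_j\pmod g$ for all $i\ge j$. Put $\ell=N-1-j$ and $k'=k-s(u)$.

Each loop of length $\ell$ with label sum $k'$ gives a different integer $n=\Phi_j(w)+u<x$. It satisfies $s(n)=k$ and $n\equiv G_jk'+u\equiv u\pmod g$. The number of these loops is
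$$r^{-k'}\rho(r)^\ell\int_{-1/2}^{1/2}\frac{\big(A(re(\vartheta))^\ell\big)_{1,1}}{\rho(r)^\ell}\,e(-k'\vartheta)\,d\vartheta.$$

By Lemma 9, the integrand is $O(\exp(-cL\vartheta^2))$. For $|\vartheta|\le L^{-2/5}$, use (6.1) and $k'=\ell\mathcal P'(t)+O(1)$. They show that the integrand equals
$$\big(A_\infty(r)_{1,1}+o(1)\big)\exp\big(-2\pi^2\mathcal P''(t)L\vartheta^2\big),$$
uniformly in $k$ and $\vartheta$. So the number of loops is $\asymp\mathcal M/\sqrt L$, as required.

For the last assertion of the theorem, take $x=\beta^{k/\mu}$. ∎

*Proof of Corollary 4(a).* By (5.1) and (6.1), the function $S(z,0)\rho(z)^{-L}$ is analytic and bounded in a fixed neighbourhood of $1$, uniformly in $x$. It equals $1$ at $z=1$, so it is $1+O(|z-1|)$. Taylor expansion of $\mathcal P$ gives
$$S(e(\vartheta),0)=x\,e(\mu L\vartheta)\exp(-2\pi^2\sigma^2L\vartheta^2)+O\big(x(|\vartheta|+L|\vartheta|^3)\exp(-cL\vartheta^2)\big)$$
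for small $\vartheta$. By Lemma 9 and (5.2), this extends to all $|\vartheta|\le1/2$. Fourier inversion yields
$$\#\{n<x:s(n)=k\}=\frac x{\sqrt{2\pi\sigma^2L}}\exp\Big(-\frac{(k-\mu L)^2}{2\sigma^2L}\Big)+O\Big(\frac xL\Big).$$

By Theorem 2 on $|z|=1$, the sum $\sum_{p<x,\,s(p)=k}\log p$ satisfies the same formula. Divide by $\log x$ and use $\sum_{p<x}(1-\log p/\log x)\ll x/L^2$. ∎

*Proof of Corollary 4(b).* By orthogonality and partial summation, it suffices to save a power of $x$ in $\sum_{n<x}\Lambda(n)z^{s(n)}$ for each fixed root of unity $z=e(\vartheta)\ne1$. Theorem 3 does this unless $z^{P(1)}=1$, so assume that $z^{P(1)}=1$. Lemma 9 and (5.2) give $S(z,0)\ll x^{1-c}$. It remains to bound $\Pi(z)$.

Let $Q\le x^{1/4}$, let $\theta\in\mathfrak M(Q)$ lie on the arc around $a/q$, and put $n=\lfloor N/4\rfloor$. The numbers $\vartheta+G_{j_0+i}\,a/q$ with $n\le i\le n+d$ are not all integers. Otherwise $q$ would divide $d$ consecutive differences $G_{i+1}-G_i$. Since $g=1$, this would force $q=1$, and then $z=1$.

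These numbers have denominator at most $Q|P(1)|$. So $|1-ze(G_{j_0+i}\theta)|\gg1/Q$ for one such $i$.

Apply (4.1) with $v=\beta^i$. It gives $\Gamma_{j_0,j-j_0}(\theta)\ll Qx^{-c}$ for $j\ge3N/4$. By (5.2), $S(z,\theta)\ll Qx^{1-c}$ on $\mathfrak M(Q)$. Together with (5.3), this yields
$$\Pi(z)\ll Q^4x^{1-c}+xN^4Q^{-4\epsilon}.$$
Take $Q$ to be a small power of $x$. ∎
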